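\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}\newcommand{\CO}{\mathcal O}
\newcommand{\CM}{\mathcal M}\newcommand{\CX}{\mathcal X}\newcommand{\CV}{\mathcal V}
\newcommand{\CL}{\mathcal L}\newcommand{\fp}{\mathfrak p}\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}\newcommand{\RH}{\mathrm H}\newcommand{\N}{\mathrm N}
\newcommand{\st}{\mathrm{st}}\newcommand{\RM}{\mathrm{RM}}
\newcommand{\DO}{\mathscr D^{\mathrm{Ort}}}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Tr}{Tr}
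\DeclareMathOperator{\cond}{cond}
\DeclareFontFamily{U}{wncy}{}\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{thm}{Theorem}[section]\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Selmer groups in moduli families]{Selmer groups in moduli families of abelian varieties with multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a dimension $g\geq2$. For all but finitely many totally real orders $\CO$ of rank $g$, and over every number field, we count the principally polarized abelian varieties with endomorphism ring $\CO$ by Faltings height. Among those with full Galois image modulo an unramified prime $\fp\mid2$, we determine the distribution of the $\fp$-Selmer group. For residue field $\F_2$ we obtain the laws of Poonen--Rains and Bhargava--Kane--Lenstra--Poonen--Rains, and $100\%$ of the varieties have $\CO$-rank at most one. For larger residue fields we obtain Shu's orthogonal distribution shifted by one. There is an analogous result for multiplication by CM fields. We also show that Shu's conjecture for real multiplication fails in the height ordering, and that in its original ordering it contradicts the generalized Szpiro conjecture.
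\end{abstract}
\maketitle

\section{Introduction}
The distribution of $2$-Selmer ranks found by Heath-Brown, Swinnerton-Dyer and Kane \cite{HB,SD,Kane} in quadratic twist families of elliptic curves is the case $q=2$ of
\[\DO_q(r)=\prod_{j\geq0}(1+q^{-j})^{-1}\prod_{j=1}^r\frac{q}{q^j-1}.\]
Poonen and Rains \cite{PR12} explained it by intersections of maximal isotropic subspaces, and predicted $\DO_p$ for the $p$-Selmer groups of all elliptic curves. The model was extended to $p^\infty$-Selmer groups in \cite{BKLPR}, and to abelian varieties with multiplication by Shu \cite{Shu}.

Let $\CO$ be the ring of integers of a totally real field $K$ of degree $g$, and let $F$ be a number field. Write $\RM_\CO(F)$ for the set of isomorphism classes of $g$-dimensional pairs $(A,\iota:\CO\to\End_F(A))$ that admit an $\CO$-linear principal polarization.

\begin{conj}[{Shu \cite[Conjecture 1.6]{Shu}}]\label{shu}
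Let $\fp\subset\CO$ have residue field $\F_q$. If $q$ is even, assume that $K$ has odd discriminant. If $\RM_\CO(F)$ is infinite and is ordered by conductor, then $\Prob(\dim_{\F_q}\Sel_\fp(A)=r)=\DO_q(r)$.
\end{conj}

This is a statement about all the points of a moduli stack. The following results over number fields are the closest to it.
\begin{itemize}
\item For all elliptic curves over $\Q$, Bhargava and Shankar computed the average size of the $n$-Selmer group for $n\leq5$; see \cite{BS} and its sequels. The distribution is unknown for every $n\geq2$.
\item Klagsbrun, Mazur and Rubin \cite{KMR14} described twist families by a Markov chain. Smith \cite{Smith} determined the distribution of $2^\infty$-Selmer groups in naturally ordered twist families, for modules without extra endomorphisms.
\item Shu \cite{ShuCM} obtained the symplectic and unitary distributions in twist families of CM abelian varieties. Bartel and Morgan \cite{BM} obtained the orthogonal and unitary distributions over $\F_q$ for quadratic twists of certain abelian varieties over $\Q$ with full rational $2$-torsion.
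\end{itemize}
In each distribution theorem listed here the point of the moduli space is fixed. We allow it to vary over the whole moduli space.

\subsection{Moduli families}
For $A/F$ of dimension $g$, let $h(A)$ be its Faltings height over $F$ and $h_\st(A)$ its stable height. Put
\[H(A)=\exp([F:\Q]h(A)/g),\qquad H_\st(A)=\exp([F:\Q]h_\st(A)/g).\]
For an order $\CO$ in a number field $K$, let $\CM_\CO(F)$ be the set of isomorphism classes of pairs $(A,\iota)$, where $A/F$ has dimension $g$ and admits a principal polarization, and $\iota:\CO\cong\End_F(A)=\End_{\overline F}(A)$. Unless we say otherwise, $\Prob$ is the limiting proportion among members with $H(A)\leq X$.

\begin{thm}\label{count}
For each $g\geq2$ there is a finite set $\Sigma_g$, consisting of orders and of number fields other than $\Q$, with the following property. Call $\CO$ \emph{large} if either
\begin{itemize}
\item $K$ is totally real of degree $g$ and $\CO\notin\Sigma_g$, or
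\item $K$ is a CM field with no subfield in $\Sigma_g$.
\end{itemize}
Let $\CO$ be large and let $F$ be any number field with $\CM_\CO(F)\neq\emptyset$. Then, for some $C>0$,
\[\#\{(A,\iota)\in\CM_\CO(F):H(A)\leq X\}\sim CX^2.\]
\end{thm}

It matters that $\Sigma_g$ does not depend on $F$. For fixed $F$, Coleman's conjecture predicts that only finitely many $\CO$ occur. On the other hand, every maximal totally real order occurs over suitable fields $F$ (Remark \ref{nonempty}).

\subsection{RM abelian varieties}
For a cofinitely generated $\Z_2$-module $S$ put $r_j(S)=\dim_{\F_2}2^{j-1}S[2^j]$. Let $P^{\mathrm{Alt}}(s|r)$ be the probability that a uniformly random alternating $r\times r$ matrix over $\F_2$ has a kernel of dimension $s$.

\begin{thm}\label{main}
Let $\CO$ be a large totally real order. Let $\fp$ be a prime with $\fp\CO_\fp=2\CO_\fp$ and residue field $\F_q$. Let $(A,\iota)$ run over all members of $\CM_\CO(F)$ for which $G_F$ has image $\SL_2(\F_q)$ on $A[\fp]$, and assume that there is at least one.
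\begin{itemize}
\item[(1)] If $q>2$, then $\Sel_\fp(A)$ is never zero, and for $r\geq0$
\[\Prob(\dim_{\F_q}\Sel_\fp(A)=r+1)=\DO_q(r).\]
\item[(2)] If $q=2$, then $\Sel_{\fp^\infty}(A)$ has corank at most one for $100\%$ of the $A$. Hence $\operatorname{rank}_\CO A(F)\leq1$ for $100\%$ of the $A$.
\item[(3)] If $q=2$ and $F$ has a real place, then coranks $0$ and $1$ each have density $1/2$, the dimension of $\Sel_\fp(A)$ has distribution $\DO_2$, and
\[\Prob\big(r_j(\Sel_{\fp^\infty}(A))=s_j\text{ for all }j\big)=\DO_2(s_1)\prod_{j\geq1}P^{\mathrm{Alt}}(s_{j+1}|s_j).\]
\end{itemize}
\end{thm}
The last formula is the law predicted in \cite{BKLPR}.

\subsection{Multiplication by CM fields and Shafarevich--Tate groups}
The next theorem concerns the split unitary case of \cite{Shu}.

\begin{thm}\label{cm}
Let $\CO$ be a large order in a CM field with $n=2g/[K:\Q]\geq3$, and let $\fp$ be a prime with $\CO_\fp=\Z_2$. Let $(A,\iota)$ run over all members of $\CM_\CO(F)$ for which $G_F$ has image $\GL_n(\F_2)$ on $A[\fp]$, and assume that there is at least one. Then $A(F)$ is finite for $100\%$ of the $A$, and for every finite abelian $2$-group $S$,
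\[\Prob(\Sha(A)[\fp^\infty]\cong S)=\frac{1}{|\Aut S|}\prod_{i\geq1}(1-2^{-i}).\]
\end{thm}

\subsection{Powers of elliptic curves}
The family $\RM_\CO(F)$ also has members that are not simple, such as $E\otimes_\Z\fa$ for an elliptic curve $E$ and an ideal $\fa$. Let $\mathfrak d$ be the different of $K$. Let $t(\CO)$ be the number of ideal classes $[\fa]$ for which $\fa^2\mathfrak d$ has a totally positive generator. Write $N_\CO(X)$ for the number of members of $\RM_\CO(\Q)$ with $H\leq X$. Hortsch \cite{Hortsch} proved that $N_\Z(X)\sim C_0X^{10}$ with $C_0>0$.

\begin{thm}\label{elliptic}
Fix $g\geq2$. For all but finitely many totally real fields $K$ of degree $g$ with no subfields other than $\Q$ and $K$, the maximal order $\CO$ satisfies, for every $\epsilon>0$,
\[N_\CO(X)=t(\CO)N_\Z(X)+O(X^{6+\epsilon}).\]
All but $O(X^{6+\epsilon})$ of the pairs counted have the form $E\otimes\fa$.
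\end{thm}

\begin{coro}\label{false}
Let $p$ be any prime. There are infinitely many real quadratic fields $K$ of odd discriminant, with $p$ inert in $K$, for which the following hold over $F=\Q$.
\begin{itemize}
\item[(1)] With the ordering by Faltings height, Conjecture \ref{shu} fails for at least one of $(\Z,p)$ and $(\CO_K,p\CO_K)$.
\item[(2)] Assume the generalized Szpiro conjecture for abelian surfaces over $\Q$, that is, $h(A)\leq\kappa\log\cond(A)+\kappa'$ for some absolute constants $\kappa,\kappa'$. Then the same is true with the ordering by conductor.
\end{itemize}
\end{coro}

These results have the following limits. We do not compute the exceptional sets. The condition on the Galois image is a real restriction, since each twist class has positive density. For odd $\fp$ we only reduce the problem for $\CM_\CO(F)$ to twist families (Theorem \ref{transfer}). Our statement about the conductor ordering is conditional.

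\subsection{Organization and conventions}
Section \ref{sparse} shows that the relevant moduli points are sparse. The use of the determinant method on subvarieties of large degree follows Ellenberg, Lawrence and Venkatesh \cite{ELV}; see also \cite{BrM}, and \cite{Mem} for torsion covers of Hilbert modular varieties. In those papers the large degree comes from a covering. Here it comes from the endomorphism ring. Section \ref{twists} deduces that a moduli family behaves as a convergent sum of twist families.

Section \ref{selmer} proves the twist theorem needed for $q>2$, which is covered neither by \cite{Smith} nor by \cite{BM}. The Markov chain is that of \cite{SD,KMR14}. We show directly that the natural distribution is stationary for it. This combines the Tur\'an--Kubilius inequality, used in the spirit of Bergelson and Richter \cite{BR}, with Linnik's application of the large sieve to powers of a sum over primes. Section \ref{higher} treats $\CO_\fp=\Z_2$, where the twist theorem is Smith's. Section \ref{powers} proves Theorem \ref{elliptic} and Corollary \ref{false}.

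We write $\End^0=\End\otimes\Q$, $\N$ for the absolute norm, and $\omega$ for the number of prime factors. A quadratic character may be trivial. For a $G_F$-stable subgroup $A[I]$, the Selmer group $\Sel_I(A)$ is the kernel of $\RH^1(F,A[I])\to\prod_v\RH^1(F_v,A)$.

\section{Monodromy and sparsity of moduli points}\label{sparse}
Let $\mathsf A_g/\Q$ be the coarse moduli space of principally polarized abelian varieties. Embed its Satake compactification in a projective space by modular forms of a fixed weight. Degrees of subvarieties are degrees of their closures. Let $H_F$ be the multiplicative Weil height relative to $F$. Faltings' comparison of heights \cite[V.4]{FC} gives a constant $a$, depending only on the embedding, such that
\begin{equation}\label{compare}
H_F(x)\ll_F H_\st(A_x)^{a}\qquad(x\in\mathsf A_g(F)).
\end{equation}
Here $A_x$ denotes the geometric abelian variety at $x$.

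\subsection{Subvarieties of bounded degree}
Let $V\subset\mathsf A_{g,\C}$ be closed and irreducible. Take its reduced preimage in the fine moduli space $Y$ of level $3$, and let $U$ be a connected component of the smooth locus. Let $\Gamma$ be the monodromy group of the abelian scheme over $U$, acting on the homology $\mathsf H_\Z$ of a fiber. Put $\Lambda_V=\End_\Gamma(\mathsf H_\Z)$, with the adjoint involution.

Let $A_V$ be the geometric generic fiber. Its endomorphisms are defined over $\C(U)$ by \cite{Silverberg}, so they extend over any normal model. It follows that for each $x\in V$ there is an injection
\begin{equation}\label{special}
\End(A_V)\hookrightarrow\End(A_x),
\end{equation}
compatible with the Rosati involutions. Its cokernel is torsion free, because an endomorphism that kills the $m$-torsion of one fiber kills that of every fiber.

\begin{prop}\label{bounded}
For each $d$, the rings with involution $\Lambda_V$, for $\deg V\leq d$, fall into a finite set $\mathcal R(d)$ of isomorphism classes.
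\end{prop}
\begin{proof}
These $V$ are parametrized by a constructible subset $T$ of a finite union of Chow varieties. The smooth loci of their reduced preimages are the fibers of a constructible subset of $T\times Y$. By Hardt's triviality theorem \cite{Hardt}, $T$ is a finite union of connected semialgebraic sets over which this family is topologically trivial. Along a path in one such set, the inclusions of the fibers into $Y$ are homotopic. Hence only finitely many conjugacy classes of groups $\Gamma$ occur.
\end{proof}

\begin{prop}\label{hodge}
Assume $\dim V>0$ and put $\mathcal E=\Lambda_V\otimes\Q$. The center of $\mathcal E$ lies in $\End^0(A_V)$. Moreover $\End(A_V)=\Lambda_V$ in each of the following cases:
\begin{itemize}
\item[(a)] the center of $\mathcal E$ is $\Q$;
\item[(b)] $\End^0(A_V)$ contains a totally real field $K$ of degree $g$.
\end{itemize}
\end{prop}
\begin{proof}
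We use three results of Deligne \cite[4.1, 4.2, 4.4]{Deligne}. The identity component of the Zariski closure of $\Gamma$ is semisimple. The algebra $\mathcal E$ is a sub-Hodge structure of $\End(\mathsf H_\Q)$, independent of the base point. The ring $\End(A_V)$ consists of the elements of $\Lambda_V$ of type $(0,0)$.

If $\Gamma$ were finite, it would be trivial because of the level structure, and the family would be constant. So $\Gamma$ is infinite, and hence nonabelian. Let $\mu$ be the Hodge projector onto $\mathsf H^{-1,0}$. The automorphism group of a polarized abelian variety is finite, so $\Gamma$ does not commute with $\mu$.

Write $\mathsf H_\C=\bigoplus_iM_i\otimes W_i$, with $W_i$ distinct irreducible $\Gamma$-modules, so that $\mathcal E_\C=\prod_i\End(M_i)$. The derivation $[\mu,\cdot]$ preserves $\mathcal E_\C$ and is therefore inner on it. Thus
\[\mu=\bigoplus_i(e_i\otimes1+1\otimes w_i).\]
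In particular $\mu$ commutes with the center of $\mathcal E$. Since $\mu$ is semisimple with two eigenvalues, for each $i$ one of $e_i,w_i$ is scalar. It suffices to show that no $w_i$ is scalar, for then $\mu$ commutes with $\mathcal E$.

In case (a) there is a single index $i$, and a scalar $w_i$ would make $\mu$ commute with $\Gamma$.

In case (b) we have $\Gamma\subset\GL_2(K)$. So $\Gamma$ acts faithfully on each of the planes $\mathsf H_\sigma$, for $\sigma:K\to\R$. The action is semisimple and $\Gamma$ is nonabelian, so each $\mathsf H_\sigma$ is irreducible. Hence each $M_i\otimes W_i$ is a sum of planes $\mathsf H_\sigma$. These planes are defined over $\R$, so $\mu$ is not scalar on any of them. By Schur's lemma, $\mu$ does not commute with $\Gamma$ on $M_i\otimes W_i$. Thus $w_i$ is not scalar.
\end{proof}

Call a number field \emph{primitive} if its only subfields are $\Q$ and itself.

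\begin{lem}\label{algebra}
Let $B/\C$ be an abelian variety of dimension $g$ that is not of CM type. Let $K\subset\End^0(B)$ be a primitive totally real field of degree $g$. Let $D$ be a semisimple algebra with $K\subsetneq D\subset\End^0(B)$. Then $D=\End^0(B)$, and $D$ is central simple over $\Q$ of dimension $g^2$.
\end{lem}
\begin{proof}
The centralizer $Z$ of $K$ in $\End^0(B)$ is a $K$-algebra with $Z\otimes\R\subset\C^g$. As $B$ is not of CM type, $Z=K$. So the center of $D$ is a proper subfield of $K$, hence is $\Q$. The double centralizer theorem gives $\dim D=g^2$. The same argument applies to $\End^0(B)$.
\end{proof}

\subsection{Rational points}
We use Broberg's theorem \cite{Broberg}, in the form recorded in \cite[Theorem 2.6]{ELV}. Let $V\subset\mathbb P^N_F$ be geometrically irreducible of dimension $n\geq1$ and degree $e$. Then its $F$-points with $H_F\leq B$ lie on $O(B^{(n+2)/e^{1/n}})$ hypersurfaces of degree $O(1)$ that do not contain $V$. The implied constants depend only on $N$, $e$ and $F$.

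\begin{lem}\label{det}
Let $S\subset\mathbb P^N_F$ be closed of dimension at most $m$. Let $P\subset S(F)$ be a set of points, none of which lies on an irreducible subvariety of $S_{\overline F}$ of positive dimension and degree at most $d$. Then $P$ has $O(B^{m(m+2)/d^{1/m}})$ points with $H_F\leq B$.
\end{lem}
\begin{proof}
Put $\theta=(m+2)/d^{1/m}$. We show by induction on $n$ that an $F$-irreducible $V\subset S$ of dimension at most $n$ and degree at most $e$ contains $O_e(B^{n\theta})$ of these points. This is clear in dimension $0$.

If $V$ is not geometrically irreducible, its $F$-points lie in the intersection of its geometric components. That intersection has smaller dimension, and bounded degree by B\'ezout's theorem. If $V$ is geometrically irreducible of positive dimension and meets $P$, then $\deg V>d$. Broberg's theorem and B\'ezout's theorem then cover the points by $O_e(B^\theta)$ subvarieties of smaller dimension and degree $O_e(1)$.
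\end{proof}

\begin{thm}\label{sparsity}
Given $g\geq2$ and $\epsilon>0$, there is a finite set $\Sigma$ of orders and of fields other than $\Q$ such that
\[\#\{x\in P:H_\st(A_x)\leq X\}\ll_{\CO,F}X^\epsilon\]
in each of the following cases.
\begin{itemize}
\item[(1)] $\CO\notin\Sigma$ is totally real of rank $g$, $F$ is any number field, and $P=\{x\in\mathsf A_g(F):\End(A_x)\cong\CO\}$.
\item[(2)] $\CO$ is an order in a CM field $K$ with no subfield in $\Sigma$, and $F$ and $P$ are as in (1).
\item[(3)] $\CO$ is the maximal order of a primitive totally real field $K\notin\Sigma$ of degree $g$, and $F=\Q$. The set $P$ consists of the moduli points of the principally polarized $A/\Q$ that are not of CM type and have $\End_\Q(A)\cong\CO$.
\end{itemize}
\end{thm}
\begin{proof}
Put $m=g(g+1)/2$ and choose $d$ with $am(m+2)/d^{1/m}\leq\epsilon$. This choice does not involve $F$. Put into $\Sigma$ the orders and the fields other than $\Q$ that have one of the following forms, with $\Lambda\in\mathcal R(d)$:
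\begin{itemize}
\item $\Lambda$ itself;
\item the center of $\Lambda_\Q$;
\item $\Lambda_\Q^G$, where the involution $\dag$ of $\Lambda$ is positive and $G\subset\Aut(\Lambda,\dag)$.
\end{itemize}
In the last case $\Aut(\Lambda,\dag)$ preserves a positive definite form on $\Lambda$. So $\Sigma$ is finite.

Consider the stack of triples $(A,\iota,\lambda)$ with $\lambda$ principal and with Rosati involution inducing complex conjugation on $\CO$. It is finite over the stack of principally polarized abelian varieties \cite[\S5]{Kottwitz}. Let $S_\CO\subset\mathsf A_g$ be its closed image, which contains $P$. By Lemma \ref{det} and (\ref{compare}), it suffices to show that no $x\in P$ lies on an irreducible $V\subset S_{\CO,\C}$ with $\dim V>0$ and $\deg V\leq d$. Suppose that one does. Then $\CO$ embeds in $\End(A_V)$.

In case (1), (\ref{special}) gives $\End(A_V)\cong\CO$. By Proposition \ref{hodge}(b), $\CO\in\Sigma$, a contradiction.

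In case (2), (\ref{special}) gives $\End^0(A_V)\cong K$. The center of $\Lambda_V\otimes\Q$ is a subfield of $K$, so it is $\Q$. By Proposition \ref{hodge}(a), $\Lambda_V\otimes\Q=K$. Thus $K=\Q$, a contradiction.

In case (3), $\End(A_V)=\Lambda_V$, and $\Lambda_V\otimes\Q\not\cong K$ because $K\notin\Sigma$. Lemma \ref{algebra} and (\ref{special}) give $\End(A_x)\cong\Lambda_V$ as rings with involution. The group $G_\Q$ acts on this ring through a subgroup $G\subset\Aut(\Lambda_V,\dag)$. Hence $K=(\Lambda_V\otimes\Q)^G\in\Sigma$, again a contradiction.
\end{proof}

We define $\Sigma_g$ to be the set $\Sigma$ for $\epsilon=1$, together with all cyclotomic fields of degree between $2$ and $2g$.

\section{Faltings heights and quadratic twists}\label{twists}
\subsection{A uniform bound}
We have
\begin{equation}\label{height}
H(A)=H_\st(A)\prod_{v\nmid\infty}\N v^{c_v(A)/g},
\end{equation}
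where $c_v(A)\geq0$ is the base change conductor. To define it, take an extension of $F_v$ over which $A$ is semistable, and consider the base change map on Lie algebras of N\'eron models. Then $c_v(A)$ is the length of its cokernel divided by the ramification index. It vanishes exactly when $A$ is semistable at $v$. Since $A$ is semistable over $F(A[15])$, a nonzero $c_v(A)$ is at least $1/e_g$, where $e_g=|\GL_{2g}(\Z/15)|$.

\begin{lem}\label{local}
Let $A$ be semistable at $v\nmid n$, where $n>1$. Let $\zeta\in\Aut(A)$ be a root of the $n$-th cyclotomic polynomial. Suppose that over $F_v^{\mathrm{nr}}$ the variety $B$ is the twist of $A$ by a character of inertia with image $\langle\zeta\rangle$. Then $B$ has conductor exponent $2g$ and $g/n\leq c_v(B)\leq g(n-1)/n$. In particular $c_v(B)=g/2$ if $n=2$.
\end{lem}
\begin{proof}
Inertia acts tamely and without invariants on the Tate module of $B$, which gives the conductor exponent. Let $\varpi$ be a uniformizer of the tame extension of degree $n$, with $\varpi^n\in F_v^{\mathrm{nr}}$. By \cite[Theorem 4.2]{Edixhoven}, the Lie algebra of the N\'eron model of $B$ consists of the twisted Galois invariants in the extended Lie algebra of $A$. Choose a basis $(e_i)$ of the Lie algebra of the N\'eron model of $A$ consisting of eigenvectors of $\zeta$. No eigenvalue is $1$. So the invariants have a basis $(\varpi^{a_i}e_i)$ with $1\leq a_i\leq n-1$.
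\end{proof}

\begin{lem}\label{uniform}
Let $A/F$ have dimension $g$, and let $\chi$ run over the quadratic characters of $F$. Then
\[\#\{\chi:H(A^\chi)\leq X\}\ll_{F,g}\big(X/H_\st(A)\big)^2.\]
If $F=\Q$, then also $\#\{\chi:\cond(A^\chi)\leq Y^g\}\ll_{g,\epsilon}Y^{1/2+\epsilon}$.
\end{lem}
\begin{proof}
Let $\mathfrak s$ be the product of the odd primes at which no quadratic twist of $A$ is semistable. Let $\mathfrak n_\chi$ be the product of the other odd primes at which $A^\chi$ is not semistable. By Lemma \ref{local}, $\mathfrak n_\chi$ determines $\chi$ up to a character unramified outside $2\mathfrak s\infty$. There are $O_F(2^{\omega(\mathfrak s)})$ such characters. By (\ref{height}), $H(A^\chi)\leq X$ implies
\[\N\mathfrak n_\chi\leq(X/H_\st(A))^2\,\N\mathfrak s^{-2/(ge_g)}.\]
Since $2^{\omega(\mathfrak s)}\ll_{F,g}\N\mathfrak s^{2/(ge_g)}$, the first bound follows. The second follows from $\mathfrak s\,\mathfrak n_\chi^{2g}\mid\cond(A^\chi)$.
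\end{proof}

\subsection{From twist families to moduli families}\label{families}
Given $A/F$, choose a finite set $\CV$ of places that contains the archimedean places, the places above $2$ and the places of bad reduction, and such that the ring $R$ of $\CV$-integers is principal. Put $F_\CV=F(\sqrt{R^\times})$. Let $\fh(\chi)$ be the product of the primes outside $\CV$ at which $\chi$ ramifies. A \emph{local family} $\CX$ is the set of quadratic characters with prescribed restrictions to the places of $\CV$. We put $\CX(X)=\{\chi\in\CX:\N\fh(\chi)\leq X\}$.

The id\`ele class group of $F$ is $(\prod_{v\in\CV}F_v^\times\times\prod_{v\notin\CV}\CO_{F_v}^\times)/R^\times$. Hence $\fh$ maps $\CX$ bijectively onto the squarefree ideals of $R$ with a given Artin symbol in $\Gal(F_\CV/F)$. So $\#\CX(X)\sim C_\CV X$, with $C_\CV>0$ independent of $\CX$. By Lemma \ref{local},
\begin{equation}\label{twistheight}
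H(A^\chi)=C_\CX\,\N\fh(\chi)^{1/2}\qquad(\chi\in\CX),
\end{equation}
where $C_\CX$ does not depend on the archimedean components of $\CX$.

\begin{thm}\label{transfer}
Let $\CO$ be large, and let $\mathcal N\subset\CM_\CO(F)$ be a nonempty union of quadratic twist classes $\mathcal T$. Then $\mathcal N$ has $\sim CX^2$ members with $H\leq X$, where $C>0$. Each $\mathcal T$ has a density $w_{\mathcal T}>0$ in $\mathcal N$, and $\sum w_{\mathcal T}=1$. A property that has density $\delta_{\mathcal T}$ in each $\mathcal T$ has density $\sum w_{\mathcal T}\delta_{\mathcal T}$ in $\mathcal N$.
\end{thm}
\begin{proof}
The only roots of unity in $\CO$ are $\pm1$. So the forms of a polarized member $(A,\lambda)$ are its quadratic twists. These are pairwise nonisomorphic, because $G_F$ acts trivially on $\Aut(A_{\overline F})$. Choose a principal polarization in each class $\mathcal T$. This assigns to $\mathcal T$ a point of $\mathsf A_g(F)$, and at most $|\Aut K|$ classes have the same point. By Theorem \ref{sparsity} there are $O(X)$ classes with $H_\st\leq X$. Therefore
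\[\sum_{\mathcal T}H_\st(\mathcal T)^{-2}<\infty.\]
By (\ref{twistheight}), the quantity $X^{-2}\#\{A\in\mathcal T:H(A)\leq X\}$ has a positive limit. By Lemma \ref{uniform}, it is $O(H_\st(\mathcal T)^{-2})$ uniformly in $X$ and $\mathcal T$. All the assertions now follow by dominated convergence.
\end{proof}

This proves Theorem \ref{count}.

\begin{remark}\label{nonempty}
Let $\CO$ be any maximal totally real order. The principally polarized Hilbert modular variety with $\mu_5$-level structure is a fine moduli space. It is smooth and geometrically connected over $\Q$, and it has real points near the standard cusp. Its monodromy is dense in $\SL_2(\CO\otimes\Z_2)$. Hilbert irreducibility \cite[\S10.6]{Serre}, applied through a generically finite map to affine space, gives a Zariski dense set of closed points with a real place at which the $2$-adic Galois image contains this group. Such points have geometric endomorphism ring $\CO$. Hence the family of Theorem \ref{main} is nonempty for infinitely many $F$ with a real place.
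\end{remark}

\section{Quadratic structures and Selmer groups of twists}\label{selmer}
In this section $(A,\lambda)/F$ is principally polarized and $\CO\subset\End_F(A)$ is a totally real order of rank $g$, fixed by the Rosati involution. We take $\fp$ with $\fp\CO_\fp=2\CO_\fp$, and put $k=\CO/\fp=\F_q$, $M=A[\fp]$ and $L=F(M)$. We assume that $G=\Gal(L/F)$ is $\SL_2(k)$. We keep the notation of \S\ref{families}.

\begin{thm}\label{twistlaw}
Suppose $q>2$. For every local family $\CX$, the proportion of $\chi\in\CX(X)$ with $\dim_k\Sel_\fp(A^\chi)=r+1$ tends to $\DO_q(r)$ as $X\to\infty$.
\end{thm}

Theorem \ref{main}(1) follows from this theorem, Lemma \ref{theta} and Theorem \ref{transfer}.

\subsection{Quadratic refinements}
The module $M$ is an orthogonal direct summand of $A[2]$. The Weil pairing restricts to a perfect alternating pairing $e:M\times M\to\F_2$ with $e(ax,y)=e(x,ay)$ for $a\in k$. Every $a\in k$ is a square, so $e(x,ax)=0$. Hence $e=\Tr_{k/\F_2}\circ\det$ for a suitable $k$-valued determinant form. The quadratic refinements of $e$ form a torsor under $M$. Let $c\in\RH^1(G,M)\subset\RH^1(F,M)$ be its class. The same construction on $A[2]$ is due to Poonen and Rains \cite{PR11}.

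\begin{lem}\label{theta}
The class $c$ lies in $\Sel_\fp(A^\chi)$ for every $\chi$, and it vanishes on every subgroup of order two of $G$. If $q=2$, then $c=0$. If $q>2$, then $c\neq0$ and $\RH^1(G,M)=kc$.
\end{lem}
\begin{proof}
By \cite[Proposition 3.6]{PR11}, the refinements of the Weil pairing on $A[2]$ correspond to the symmetric line bundles that induce $\lambda$. The image of this torsor in $\RH^1(F,A)$ is locally trivial by \cite[Lemma 1]{PS}. Taking the $\fp$-component gives $c\in\Sel_\fp(A)$. The pair $(M,e)$ does not change under twisting, so the same holds for every $A^\chi$.

An involution of $G$ interchanges the two vectors of some basis. In that basis, a form $\Tr(\alpha xy)$ is an invariant refinement.

The group $G$ is transitive on $M\setminus0$. So a $G$-invariant refinement takes a constant value $\varepsilon$ there, and then $e(x,y)=\varepsilon$ for all distinct nonzero $x,y$. For $q=2$ this holds with $\varepsilon=1$. For $q>2$, taking $y=ax$ gives $\varepsilon=0$ and hence $e=0$, which is absurd.

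Finally, by Dickson's classification of subgroups, $G$ is generated by an element $\gamma$ of order $q+1$ and an involution $\tau$. Every class has a cocycle that vanishes at $\gamma$. Such a cocycle is determined by its value at $\tau$, which lies in the line $M^\tau$. So $\dim_k\RH^1(G,M)\leq1$.
\end{proof}

\begin{remark}
For $q>2$ the lemma contradicts \cite[Proposition 3.11(1)]{Shu}. The refinement written down there depends on a basis and is not Galois invariant.
\end{remark}

\subsection{Local cohomologies}
Let $\CL_v(\chi_v)\subset\RH^1(F_v,M)$ be the Kummer image of the twist by $\chi_v$. It is a $k$-subspace, equal to its orthogonal complement for the Tate pairing $\langle\ ,\ \rangle_v$. The theta group of the pullback of the Poincar\'e bundle by $(1,\lambda)$ gives quadratic forms $Q_v:\RH^1(F_v,M)\to\Q/\Z$ that refine this pairing. They vanish on the Kummer images, and $\sum_vQ_v$ vanishes on global classes \cite[\S4]{PR12}. The forms $Q_v$ are unchanged by quadratic twisting \cite[Lemma 10.6]{Morgan}.

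Let $v\notin\CV$. If $\chi_v$ is unramified, then $\CL_v(\chi_v)$ is the unramified subspace $U_v$. If $\chi_v$ is ramified, then $\CL_v(\chi_v)$ is the image of the rational $\fp$-torsion, and the class of a point $x$ takes the value $x$ on a generator of inertia. In that case
\begin{equation}\label{transverse}
\RH^1(F_v,M)=U_v\oplus\CL_v(\chi_v),\qquad\dim_kU_v=\dim_k\RH^0(F_v,M).
\end{equation}

\begin{lem}\label{step}
Let $S\subset\RH^1(F,M)$ be defined by local conditions $\CL_w(\chi_w)$, for arbitrary local characters $\chi_w$ of which almost all are unramified. Let $v\notin\CV$ be a prime whose Frobenius in $G$ is an involution, with $\chi_v$ unramified. Define $S'$ by replacing $\chi_v$ with a ramified character. Then $\dim_kS'=\dim_kS+1$ if $S$ restricts to zero at $v$, and $\dim_kS'=\dim_kS-1$ otherwise.
\end{lem}
\begin{proof}
Write $U_v=kx$, and let $ky$ be the new local condition. For $a,b\in k$ we have $Q_v(a(x+by))=\langle x,a^2by\rangle_v$. If $b\neq0$, this is nonzero for some $a$. So $kx$ and $ky$ are the only lines on which $Q_v$ vanishes.

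Let $S^+$ be the group defined with no condition at $v$. By Poitou--Tate duality its image in $\RH^1(F_v,M)$ is a line. By reciprocity $Q_v$ vanishes on this line. If the line is $kx$, then $S=S^+$ and $S'$ has codimension one in it. If the line is $ky$, then $S$ restricts to zero at $v$ and has codimension one in $S'=S^+$.
\end{proof}

\subsection{Exceptional characters}
Fix a finite extension $L'/F$ and a constant $B>0$. For large $X$ put
\[z_1=\exp((\log X)^{1/3}),\qquad z_2=\exp((\log X)^{1/2}).\]
For a quadratic character $\psi$ of $L'$, let $\mathfrak r(\psi)$ be the product of the primes of $F$ outside $\CV$ above which $\psi$ ramifies. Call $\psi\neq1$ \emph{exceptional} if $\N\mathfrak r(\psi)\leq X$ and
\[\Big|\sum_{\N\mathfrak l\leq y}\psi(\mathfrak l)\Big|>y(\log X)^{-B}\]
for some $y\in[z_1,z_2]$, where $\mathfrak l$ runs over the primes of $L'$.

\begin{lem}\label{sieve}
We have $\sum_{\psi\text{ exceptional}}\N\mathfrak r(\psi)^{-1}\ll1/\log X$.
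\end{lem}
\begin{proof}
We use a weak form of the large sieve over $L'$ \cite{Huxley}. There is a constant $C_1$ such that, for $Z\geq D^{C_1}$,
\[\sum_\psi\Big|\sum_{\N\fa\leq Z}b(\fa)\psi(\fa)\Big|^2\ll Z\sum_\fa|b(\fa)|^2,\]
where $\psi$ runs over the primitive ray class characters with conductor of norm at most $D$.

Let $2\leq T\leq X$. We count the exceptional $\psi$ with $\N\mathfrak r(\psi)\leq T$. Their conductors have norm at most $D=T^{O(1)}$. After halving the threshold, we may restrict $y$ to a geometric progression of ratio $1+(\log X)^{-B-1}$. It has at most $(\log X)^{B+2}$ terms.

Fix such a $y$, and let $j\geq1$ be least with $y^j\geq D^{C_1}$. Then $j-1\ll\log T/(\log X)^{1/3}$, so $4j\leq\log X$. The $j$-th power of the sum over primes has coefficients with $0\leq b(\fa)\leq j!$ and $\sum b(\fa)\leq y^j$. Apply the large sieve with $Z=y^j$. The number of $\psi$ that exceed the halved threshold at $y$ is
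\[\ll j!\,\big(4(\log X)^{2B}\big)^j\leq(\log X)^{(2B+1)j}\ll(\log X)^{2B+1}T^{1/2}.\]
So the count is $O((\log X)^{3B+3}T^{1/2})$. By the Siegel--Walfisz theorem for $L'$ \cite{Goldstein}, it is zero for $T\leq(\log X)^{6B+8}$ once $X$ is large. A dyadic summation finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{twistlaw}}
Let $\mathsf P$ be the Markov operator on measures on $\Z_{\geq0}$ that moves $r$ to $r+1$ with probability $q^{-r}$, and to $r-1$ otherwise. A stationary probability measure $\pi$ satisfies $\pi(r+1)(1-q^{-r-1})=\pi(r)q^{-r}$. So $\DO_q$ is the only one. Errors in identities between measures will be taken in the $\ell^1$-norm.

Let $\chi\in\CX$ and $\fh=\fh(\chi)$. For $u=(u_w)_{w\mid\fh}$ with $u_w\in\F_2$, define $S(\chi,u)$ like $\Sel_\fp(A^\chi)$, except that $\chi_w$ is multiplied by the nontrivial unramified quadratic character whenever $u_w=1$. Every local character extends to a global one, so $c\in S(\chi,u)$ by Lemma \ref{theta}. Put $r(\chi,u)=\dim_kS(\chi,u)-1$. Let $\delta_\chi$ be the point mass at $r(\chi,0)$, and let $\nu_\chi$ be the law of $r(\chi,u)$ for uniform $u$. Let $\mu_X$ and $\nu_X$ be the averages of $\delta_\chi$ and $\nu_\chi$ over $\CX(X)$. We must show that $\mu_X\to\DO_q$.

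Let $\mathcal P_0$ be the set of primes outside $\CV$ that split in $F_\CV$ and whose Frobenius has no nonzero fixed vector in $M$. Let $\mathcal P_1$ be the set of those that split in $F_\CV$ and whose Frobenius is an involution. Since $G$ is perfect, these sets have positive densities $\rho_0$ and $\rho_1$.

For $v$ in either set there is a quadratic character $\eta_v$ that is trivial at $\CV$ and ramified exactly at $v$. If $\pi_w$ generates the prime $w\neq v$ of $R$, then $\eta_v(\mathrm{Frob}_w)$ is the quadratic residue symbol $(\pi_w/v)$. Write $u(v)$ for the vector of these symbols at $w\mid\fh$, taken additively. For $v\in\mathcal P_0$ we have $\RH^1(F_v,M)=0$, and so
\begin{equation}\label{lazy}
\nu_{\chi\eta_v}=\nu_\chi\qquad(v\in\mathcal P_0,\ v\nmid\fh).
\end{equation}

\emph{Step 1: independence.} Fix an involution $\tau\in G$. Put $L'=L^\tau$ and $M_\tau=M/(\tau-1)M$. Let $Y_\fh\subset\RH^1(F,\F_2)$ and $Z_\fh\subset\RH^1(F,M)$ be the groups of classes unramified outside $\CV$ and $\fh$. Evaluation of cocycles defines a homomorphism
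\[\Phi:G_{L'}\longrightarrow\mathcal G_\fh:=\Hom(Y_\fh,\F_2)\times\Hom_k(Z_\fh/kc,M_\tau)\times\langle\tau\rangle.\]
It is well defined by Lemma \ref{theta}, and it is unramified outside $\CV$ and $\fh$. Also $|\mathcal G_\fh|\leq C_2^{\omega(\fh)+1}$ for a constant $C_2$.

We claim that $\Phi$ is surjective. Fix a nonzero functional $\varphi:M\to M_\tau\to\F_2$. Every character of the product of the first two factors is given by a pair $(\eta,s)\in Y_\fh\times Z_\fh/kc$. Suppose that it vanishes on $\Phi(G_L)$, so that $\eta=\varphi\circ s$ on $G_L$.

If $s\neq0$, then $s|_{G_L}\neq0$ by Lemma \ref{theta}. This homomorphism $G_L\to M$ is equivariant, hence surjective. Since $\eta$ is invariant under conjugation, $\varphi$ would be $G$-invariant, which is impossible. So $s=0$. Then $\eta=0$ because $G$ is perfect. This proves the claim.

\emph{Step 2: adding one prime.} Choose $B$ with $C_2^{2\log\log X+1}\leq(\log X)^{B-2}$ for large $X$. Call $\chi$ \emph{good} if $\omega(\fh)\leq2\log\log X$ and no exceptional $\psi$ has $\mathfrak r(\psi)\mid\fh$. By Lemma \ref{sieve} and the Tur\'an--Kubilius inequality,
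\begin{equation}\label{bad}
\#\{\chi\in\CX(X'):\chi\text{ is not good}\}=o(X')\quad\text{uniformly for }X/z_2\leq X'\leq X.
\end{equation}

Let $\chi$ be good and let $y\in[z_1,z_2]$. No nontrivial character of $\mathcal G_\fh$ is exceptional. By orthogonality, the Frobenius elements of the primes of $L'$ with norm in $(z_1,y]$ are equidistributed in $\mathcal G_\fh$, with total error $O(y(\log X)^{-2})$. This error absorbs the primes above $\fh$ and those of relative degree greater than one.

The remaining primes with last coordinate $\tau$ lie above the primes $v$ of $F$ whose Frobenius is an involution. The same number of them lie above each such $v$. The first coordinate determines whether $v$ splits in $F_\CV$, and it determines $u(v)$. These data are independent, since $Y_\fh$ is the direct sum of $R^\times/R^{\times2}$ and the group with basis $(\pi_w)_{w\mid\fh}$. The second coordinate is the restriction map $Z_\fh/kc\to U_v$.

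So, as $v$ runs over $\mathcal P_1$, the vector $u(v)$ and the restriction map are uniform and independent, up to the stated error. For any fixed $u$, the group $S(\chi,u+u(v))/kc$ therefore has dimension distributed as $\nu_\chi$. When this dimension is $r$, the group restricts to zero at $v$ with probability $q^{-r}$. Making the character at $v$ ramified turns $S(\chi,u+u(v))$ into $S(\chi\eta_v,u)$, with either value of the coordinate at $v$.

Let $n(y)$ be the number of all primes of $F$ with norm in $(z_1,y]$. Lemma \ref{step} and the Chebotarev theorem for the fixed field $LF_\CV$ now give
\begin{equation}\label{onestep}
\sum_{\substack{v\in\mathcal P_1,\ v\nmid\fh\\z_1<\N v\leq y}}\delta_{\chi\eta_v}=\rho_1n(y)\,\mathsf P\nu_\chi+O\big(y(\log X)^{-2}\big).
\end{equation}
Averaging over $u$ gives the same formula with $\nu_{\chi\eta_v}$ on the left. By (\ref{lazy}), the sum of $\nu_{\chi\eta_v}$ over $\mathcal P_0$ is $\rho_0n(y)\nu_\chi$, with the same error.

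\emph{Step 3: stationarity.} Put $\ell=\sum_{z_1<\N v\leq z_2}\N v^{-1}$, so that $\ell\asymp\log\log X$. Put $y_\chi=\min(z_2,X/\N\fh(\chi))$, with $n(y)=0$ for $y<z_1$, and define
\[\nu'_X=\frac{1}{\ell\,\#\CX(X)}\sum_{\chi\in\CX(X)}n(y_\chi)\nu_\chi.\]
Let $\omega_i(\chi')$ count the primes of $\mathcal P_i$ with norm in $(z_1,z_2]$ that divide $\fh(\chi')$. By the Tur\'an--Kubilius inequality,
\[\sum_{\chi'\in\CX(X)}|\omega_i(\chi')-\rho_i\ell|=o(\ell X).\]
The pairs $(\chi',v)$ counted by $\omega_i$ correspond, through $\chi'=\chi\eta_v$, to the pairs $(\chi,v)$ with $v\in\mathcal P_i$, $v\nmid\fh(\chi)$ and $z_1<\N v\leq y_\chi$.

Sum the three formulas of Step 2 over the good $\chi$, with $y=y_\chi$. The error terms contribute
\[O\Big((\log X)^{-2}\sum_\chi X/\N\fh(\chi)\Big)=O(X/\log X).\]
By (\ref{bad}), the other $\chi$ account for $o(\ell X)$ pairs. We obtain
\[\mu_X=\mathsf P\nu'_X+o(1),\qquad\nu_X=\mathsf P\nu'_X+o(1),\qquad\nu_X=\nu'_X+o(1).\]
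Hence $\mu_X-\mathsf P\mu_X\to0$.

It remains to show that no mass escapes. By \cite[Theorem 2.6]{Smith}, the size of $\Sel_\fp(A^\chi)$, divided by the largest Tamagawa ratio of a Galois submodule of $M$, has bounded average. Since $M$ is irreducible over $\F_2$, these ratios equal $1$. So the measures $\mu_X$ are tight. Every limit point is then a stationary probability measure, and hence equals $\DO_q$.\qed

\section{Higher Selmer groups and Shafarevich--Tate groups}\label{higher}
Now let $\CO_\fp=\Z_2$. Put $N=A[\fp^\infty]$ with its Kummer local conditions, and $M=N[2]$. We use the following special case of \cite[Theorem 2.14]{Smith}.

\begin{thm}[Smith]\label{smith}
Suppose that $M$ is irreducible and has no equivariant automorphism other than the identity. Suppose that no nonzero class in $\RH^1(F,M)$ or $\RH^1(F,M^*)$ vanishes on all procyclic subgroups. Fix a local family $\CX$. In each of the following cases, the law of $(r_j(\Sel N^\chi))_{j\geq1}$ on $\CX(X)$ converges in total variation.
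\begin{itemize}
\item[(a)] $N$ has an alternating structure, and $\sigma\mapsto\dim M^\sigma\bmod2$ is a homomorphism. Then the parity $\beta(\CX)$ of $r_1$ is constant on $\CX$. The limit is the Markov chain with transitions $P^{\mathrm{Alt}}$ whose initial law is $\DO_2$ conditioned on this parity.
\item[(b)] $M\not\cong M^*$, and $\sum_{v\in\CV}(\dim\CL_v(\chi_v)-\dim\RH^0(F_v,M))=0$. Then the limit is the Markov chain given by kernels of uniformly random square matrices. This is the law of the sequence $(r_j)$ of a Cohen--Lenstra random $2$-group.
\end{itemize}
\end{thm}

The first hypotheses hold whenever the image of $G_F$ is $\GL_n(\F_2)$ with $n\geq2$. Only the condition on cohomology needs a proof. A class that vanishes on all procyclic subgroups comes from $\GL_n(\F_2)$. It defines an affine action on $\F_2^n$ in which every element has a fixed point. By Jordan's theorem this action is not transitive. An element of order $2^n-1$ fixes one point and permutes the others transitively. So the whole group fixes that point, and the class is zero.

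\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Here $G=S_3$. The Weil pairing on $T=T_\fp A$ is alternating, the local conditions are self-dual, and $e$ has an invariant refinement by Lemma \ref{theta}. So $N$ has an alternating structure. The parity of $\dim M^\sigma$ is the sign character of $S_3$. Thus Theorem \ref{smith}(a) applies. The chain ends in the state $\beta(\CX)$ almost surely, so (2) follows from Theorem \ref{transfer}.

Let $w$ be a real place. By (\ref{twistheight}), two local families that differ only at $w$ have equal density in their twist class. To prove (3), it suffices to show that they have opposite parities.

Let $\chi$ lie in one of them. Choose $\eta$ nontrivial at $w$, and trivial at the other places of $\CV$ and at the primes of $\fh(\chi)$. Since $c=0$, the Tate pairings are alternating \cite[Theorem 3.9]{PR11}, so the $Q_v$ take values in $\frac12\Z/\Z$. The parity formula \cite[Theorem 3.9]{KMR13} then gives
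\[\dim\Sel_\fp(A^{\chi\eta})-\dim\Sel_\fp(A^\chi)\equiv\sum_vd_v\pmod2,\quad d_v=\dim\frac{\CL_v(\chi_v)}{\CL_v(\chi_v)\cap\CL_v(\chi_v\eta_v)}.\]
Let $F(\sqrt\Delta)$ be the quadratic subfield of $L$, and define $\varepsilon_v\in\F_2$ by $\eta_v(\Delta)=(-1)^{\varepsilon_v}$. Then $\sum_v\varepsilon_v=0$.

For $v\mid\fh(\eta)$, (\ref{transverse}) shows that $d_v$ is odd exactly when Frobenius is a transposition. So $d_v\equiv\varepsilon_v$. At the other places $v\neq w$, both numbers vanish.

If complex conjugation at $w$ is a transposition, then $\RH^1(F_w,M)=0$, so $d_w=0$ and $\varepsilon_w=1$. Otherwise $\varepsilon_w=0$, and $T=T^+\oplus T^-$ with summands of rank one. The Kummer image is the image of $\RH^1(F_w,T)$, namely $\Hom(\Z/2,T^-/2T^-)$. Twisting interchanges $T^+$ and $T^-$, so $d_w=1$. In both cases $\sum_vd_v$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cm}]
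For $n\geq3$, the natural module of $\GL_n(\F_2)$ is not self-dual. It remains to check the sum in Theorem \ref{smith}(b). Replacing $A$ by $A^\chi$, the term at $v$ is
\[\dim A(F_v)/\fp A(F_v)-\dim A(F_v)[\fp].\]
At a finite place this is the $\Z_2$-rank of the $\fp$-adic completion of $A(F_v)$. The finite places therefore contribute $\dim_K\Lie(A)=n[F:\Q]/2$ in total. A complex place contributes $-n$, and a real place contributes $-n/2$. So the sum is zero.

By Theorems \ref{smith} and \ref{transfer}, $\Sel_{\fp^\infty}(A)$ has the Cohen--Lenstra distribution. In particular it is finite for $100\%$ of the $A$. When it is finite, $A(F)$ is finite and $\Sel_{\fp^\infty}(A)=\Sha(A)[\fp^\infty]$.
\end{proof}

\section{Powers of elliptic curves}\label{powers}
Let $K$ be a primitive totally real field of degree $g\geq2$, with maximal order $\CO$. We assume that $K$ is not the real subfield of a cyclotomic field. We also assume that $K$ lies outside the set $\Sigma$ of Theorem \ref{sparsity} for some exponent $\epsilon_0\leq1$.

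Let $(A,\iota)\in\RM_\CO(\Q)$, and suppose that $A$ is not of CM type. By Lemma \ref{algebra}, $\End_\Q^0(A)$ is either $K$ or central simple of dimension $g^2$. In the second case it acts on the $g$-dimensional $\Q$-space $\Lie(A)$, so it is $\mathrm M_g(\Q)$. Hence every member has one of three types:
\begin{itemize}
\item[(I)] $A$ is $\Q$-isogenous to $E^g$, for an elliptic curve $E/\Q$ without CM;
\item[(II)] $A$ is not of CM type and $\End_\Q(A)=\CO$;
\item[(III)] $A$ is of CM type over $\overline\Q$.
\end{itemize}

\begin{lem}\label{rare}
Among the members with $H\leq X$, there are $O(X^2)$ of type (II) and $O(X^{6+\epsilon})$ of type (III). There are $O(Y^{1/2+\epsilon})$ members of type (III) with conductor at most $Y^g$.
\end{lem}
\begin{proof}
A point of $\mathsf A_g$ underlies a bounded number of geometric classes of triples $(A,\iota,\lambda)$. In type (II) such a triple has automorphism group $\{\pm1\}$, so its forms are its quadratic twists. Now sum Lemma \ref{uniform} over the moduli points, using Theorem \ref{sparsity}(3).

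Over $\Q$ there are finitely many geometric isomorphism classes of CM abelian varieties of dimension $g$ \cite[Theorem 2.5]{OS}. Each has finitely many principal polarizations up to isomorphism \cite{NN}. So in type (III) we may fix a triple and count its forms.

They are parametrized by $\RH^1(\Q,\mu)$, where $\mu$ is a group of roots of unity in a CM quadratic extension of $K$. Our assumptions on $K$ give $|\mu|\leq6$. Let $m$ be the product of the primes, outside a fixed finite set, at which a class ramifies. There are $O(6^{\omega(m)})$ classes with a given $m$. By Lemma \ref{local}, the corresponding form has $H\gg m^{1/6}$, and its conductor is divisible by $m^{2g}$. Both bounds follow.
\end{proof}

\begin{lem}\label{lattice}
There is an absolute integer $m_0$ with the following property. Let $A$ be of type (I), and put $\fa=\Hom_\Q(E,A)$. Then the evaluation isogeny $E\otimes\fa\to A$ has kernel killed by $m_0$. It is an isomorphism if $G_\Q\to\Aut E[\ell]$ is surjective for every prime $\ell$.
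\end{lem}
\begin{proof}
Let $R_\ell\subset\End(T_\ell E)$ be the $\Z_\ell$-algebra generated by $G_\Q$. It is the full algebra when $E[\ell]$ is absolutely irreducible. By Mazur \cite{Mazur}, $E[\ell]$ is irreducible for $\ell>163$, and it is then absolutely irreducible because it is odd. For each remaining $\ell$, Arai \cite{Arai} shows that the Galois image contains a principal congruence subgroup of level independent of $E$. Hence $R_\ell\supset m_0\End(T_\ell E)$ for all $\ell$, with $m_0$ absolute.

Let $e_1,e_2$ be a basis of $T_\ell E$. Write an element of $T_\ell A$ as $e_1\otimes u_1+e_2\otimes u_2$, with $u_j\in\fa\otimes\Q_\ell$. Applying $m_0$ times the matrix units gives $e_i\otimes m_0u_j\in T_\ell A$ for all $i,j$. Since $\fa\otimes\Z_\ell$ is saturated in $\Hom(T_\ell E,T_\ell A)$, we get $m_0u_j\in\fa\otimes\Z_\ell$. In the surjective case the same argument works with $m_0=1$.
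\end{proof}

It follows that, for each $E$, at most $W=W(\CO)$ members are isogenous to $E^g$. Each of them has $H(A)\asymp H(E)$, since $H(E\otimes\fa)=H(E)$.

\begin{proof}[Proof of Theorem \ref{elliptic}]
Let $E$ be without CM. The $\CO$-linear polarizations of $E\otimes\fa$ correspond to the integral forms $\Tr(\xi xy)$ on $\fa$ with $\xi$ totally positive. Such a polarization is principal exactly when $\xi\fa^2\mathfrak d=\CO$. The pair $E\otimes\fa$ determines both $E$ and the class of $\fa$. So each $E$ contributes exactly $t(\CO)$ members of this form.

By Grant \cite{Grant}, there are $O(Z^3)$ curves $y^2=x^3+ax+b$ with $\max(|a|^3,b^2)\leq Z^6$ for which some representation modulo a prime is not surjective. These include the CM curves. For a minimal such equation, $\max(|a|^3,b^2)\ll H(E)^{12+\epsilon}$ by \cite{Silverman}. So $O(X^{6+\epsilon})$ of these curves have $H(E)\ll X$. The theorem now follows from Lemmas \ref{rare} and \ref{lattice}.
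\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
Take $K=\Q(\sqrt D)$, where $D\equiv1\pmod4$ is a sufficiently large prime such that $p$ is inert. The narrow class number is odd, so $t(\CO)=1$. Put $\fp=p\CO$. Since $\Sel_\fp(E\otimes\fa)=\Sel_p(E)\otimes\fa$, we have
\begin{equation}\label{same}
\dim_{\F_{p^2}}\Sel_\fp(E\otimes\fa)=\dim_{\F_p}\Sel_p(E).
\end{equation}
By Theorem \ref{elliptic}, the two limiting distributions in the height ordering agree if they exist. As $\DO_p\neq\DO_{p^2}$, this proves (1).

For (2), take $\epsilon_0=\min(1,1/(10\kappa))$ and consider the members with conductor at most $Y^2$. They satisfy $H_\st\ll Y^\kappa$. By Theorem \ref{sparsity}(3), those of type (II) lie in $O(Y^{1/10})$ twist classes. By Lemmas \ref{uniform} and \ref{rare}, types (II) and (III) together have $O(Y^{3/5+\epsilon})$ members.

Let $n_E(Y)$ be the number of elliptic curves without CM of conductor at most $Y$. Counting Weierstrass equations gives $n_E(Y)\gg Y^{5/6}$. So the total number of members is at most $(W+o(1))n_E(Y)$. Each such curve gives a member $E\otimes\fa$, of conductor $\cond(E)^2$. If both instances of the conjecture held, (\ref{same}) would give
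\[\DO_{p^2}(r)\geq W^{-1}\DO_p(r)\quad\text{for all }r.\]
This fails for large $r$, because $\DO_q(r)\asymp q^{-r(r-1)/2}$.
\end{proof}

\end{document}
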